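\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathrm m}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{On sub-Finsler Carnot groups with lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
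\thanks{{\it 2020 Mathematics Subject Classification.} Primary 53C23, 53C17.
Keywords: curvature-dimension condition, Carnot group, sub-Finsler distance, rectifiability.}

\begin{document}
\begin{abstract}
We show that a sub-Finsler Carnot group satisfying the curvature-dimension condition $CD(K,N)$ is a normed space, for an arbitrary norm and an arbitrary reference measure of full support. This proves a conjecture stated by Magnabosco, Mondino and Rossi, and implies that finitely generated groups quasi-isometric to $CD(0,N)$ spaces are virtually abelian.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Statement of Main Results}

The simplest non-Riemannian spaces that satisfy the curvature-dimension condition of Lott, Sturm and Villani \cite{LV,St} are the finite-dimensional normed spaces. Their non-commutative relatives are the sub-Finsler Carnot groups, which appear as tangent cones of metric spaces \cite{LD} and as asymptotic cones of nilpotent groups \cite{P1}. When the norm is Euclidean, non-commutativity is known to be incompatible with a lower Ricci bound. Juillet proved this for the Heisenberg groups \cite{J1}, and it was later extended to Carnot groups and to sub-Riemannian manifolds \cite{AS,J2,RS,NP}. Less is known for other norms. Magnabosco and Rossi treated smooth, strongly convex norms \cite{MR}. Borza, Magnabosco, Rossi and Tashiro treated all norms on the three-dimensional Heisenberg group \cite{BMRT}.

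Our subject is the general case. In their work on the rectifiability of $CD(K,N)$ spaces, Magnabosco, Mondino and Rossi formulate it as follows.

\begin{conjecture}[\cite{MMR}]\label{conj}
If a sub-Finsler Carnot group with its Hausdorff measure satisfies $CD(0,N)$ for some $N>1$, then it is a finite-dimensional normed space.
\end{conjecture}

Some notation is needed for the statement. A Carnot group $G$ is a simply connected Lie group with stratified Lie algebra $V_1\oplus\dots\oplus V_s$. Every norm $\|\cdot\|$ on $V=V_1$ defines a left-invariant sub-Finsler distance $d_{\|\cdot\|}$. We fix a Euclidean norm $|\cdot|$ and write $d_c=d_{|\cdot|}$. All sub-Finsler distances on $G$ are bi-Lipschitz equivalent to $d_c$.

We prove the conjecture in a stronger form, in which neither the distance nor the measure has to be invariant.

\begin{theorem}[Carnot groups]\label{main}
Let $G$ be a Carnot group, let $d$ be a distance on $G$ that is bi-Lipschitz equivalent to $d_c$, and let $\m$ be a locally doubling Radon measure with full support. If $(G,d,\m)$ satisfies $CD(K,\infty)$ for some $K\in\R$, then $G$ is abelian.
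\end{theorem}

For finite $N$ the condition $CD(K,N)$ implies both $CD(K,\infty)$ and local doubling. So Conjecture \ref{conj} is a special case of the following.

\begin{corollary}\label{maincor}
If a sub-Finsler Carnot group with a Radon measure of full support satisfies $CD(K,N)$ for some $K\in\R$ and $N\in[1,\infty)$, then it is a normed space.
\end{corollary}

\begin{corollary}[Sub-Finsler manifolds]\label{cor:mfd}
Let $O$ be a nonempty open subset of a sub-Riemannian manifold $M$ on which the distribution has rank less than $\dim M$. Then no open subset of a $CD(K,N)$ space, $N<\infty$, is bi-Lipschitz homeomorphic to $O$. In particular, no complete sub-Finsler distance for this distribution satisfies $CD(K,N)$ with respect to any measure of full support.
\end{corollary}

\begin{remark}
The results in \cite{RS,NP} also cover sub-Riemannian structures whose rank drops only on a nowhere dense set. We do not treat the sub-Finsler version of that case.
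\end{remark}

Whether all $CD(K,N)$ spaces are rectifiable is a long-standing question. Li \cite{Li} recently proved rectifiability in the non-collapsed case, that is for finite upper $N$-density, even under the measure contraction property. Without non-collapsing, part (ii) of the next corollary was obtained in \cite{MMR} for $n<5$.

\begin{corollary}[Rectifiability]\label{cor:rect}
Let $(X,d,\m)$ be a $CD(K,N)$ space, $N<\infty$, whose pointed Gromov--Hausdorff tangent cone is unique at $\m$-a.e.\ point.
\begin{enumerate}[(i)]
\item At $\m$-a.e.\ point the tangent cone is a finite-dimensional normed space.
\item Assume also that there is $n>0$ such that for $\m$-a.e.\ $x$
\[
0<\liminf_{r\to0}r^{-n}\m(B_r(x))\le\limsup_{r\to0}r^{-n}\m(B_r(x))<\infty .
\]
Then $n$ is an integer, and up to an $\m$-null set $X$ is covered by countably many Lipschitz images of Borel subsets of $\R^n$.
\end{enumerate}
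\end{corollary}

We do not know whether tangent cones of $CD(K,N)$ spaces are always unique almost everywhere, so the general rectifiability question is not settled here.

The proof of Theorem \ref{main} passes through a statement about arbitrary norms that may be of independent interest.

\begin{definition}\label{def:stable}
Let $(V,\|\cdot\|)$ be a finite-dimensional normed space with an auxiliary Euclidean norm $|\cdot|$. A segment $[b,b+w]\subset V$, $w\neq0$, is \emph{$\Lambda$-stable} if for all square integrable random vectors $\xi,\xi'$ in $V$
\[
\xi'\in[b,b+w],\quad \E\xi=\E\xi',\quad \E\|\xi\|^2\le\E\|\xi'\|^2
\quad\Longrightarrow\quad \E|\xi-b|\le\Lambda|w| .
\]
\end{definition}

\begin{theorem}\label{th:segments}
Let $\omega\ne0$ be an alternating bilinear form on a finite-dimensional normed space $V$. Then there are $\Lambda<\infty$ and $\Lambda$-stable segments $[b_i,b_i+w_i]$ such that
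\begin{equation}\label{eq:seq}
b_i\to b,\qquad w_i\to0,\qquad w_i/|w_i|\to\bar w,\qquad \omega(b,\bar w)\ne0 .
\end{equation}
\end{theorem}

We now describe the difficulty and the plan of the proof. The arguments of \cite{MR,BMRT} rely on a smooth exponential map or on explicit formulas for geodesics. For a general norm neither is available. Geodesics can branch, and they can turn abruptly when their covector meets the singular set of the dual norm, which may be dense.

A similar difficulty occurs in the gluing theorem of Kapovitch, Ketterer and Sturm \cite{KKS}, where it is not known how an individual geodesic meets the seam of a glued space. They work instead with the needles of a $1$-Lipschitz function. They discard a part of the seam of vanishing codimension one measure, and control the rest on average by a bound of order $r$ for $r$-neighborhoods. Our argument to disprove a curvature bound resembles this scheme, with the singular set of the dual norm in the role of the seam. Since our spaces may branch, the localisation theorems \cite{CMo,CMi} used in \cite{KKS} do not apply. But we only need linear functions of the first layer, and their needles are explicit.

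Sliding a measure along these needles with velocity $b$ does not change its entropy. We perturb the velocity within a short segment $[b,b+w]$. If $[b,w]\ne0$, this can lower the final entropy by a large multiple of $|w|$. By convexity the entropy then has to drop already at small times along some optimal transport, and this forces that transport to deviate from the needles by much more than $|w|$. For a stable segment this is impossible. The averaging over the seam enters in Theorem \ref{th:segments}, which provides stable segments with $[b,w]\neq0$.

\begin{remark}
The condition $CD$ cannot be replaced by the measure contraction property in Corollary \ref{maincor}: the sub-Riemannian Heisenberg group satisfies $MCP(0,5)$ \cite{J1}.
\end{remark}

\subsection{Application to fundamental groups}

By a theorem of Cheeger and Gromoll \cite{CG}, the fundamental group of a closed manifold with nonnegative Ricci curvature is virtually abelian. Mondino and Wei proved an analogue for $RCD(0,N)$ spaces \cite{MW}. Both proofs use the isometric splitting theorem, which fails for $CD(0,N)$ spaces. Volume comparison alone only leads to virtually nilpotent groups. Theorem \ref{main} closes this gap.

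\begin{theorem}\label{th:groups}
A finitely generated group $\Gamma$ that is quasi-isometric to a $CD(0,N)$ space $X$, $N<\infty$, is virtually abelian. In particular, this holds for every group that acts properly discontinuously and cocompactly by isometries on such a space.
\end{theorem}

\begin{proof}
The space $X$ is doubling, so $\Gamma$ has polynomial growth. By Gromov's theorem \cite{Gr} it has a torsion-free nilpotent subgroup $\Gamma'$ of finite index. Let $\mathfrak n$ be the Lie algebra of the Malcev completion of $\Gamma'$. By Pansu's theorem \cite{P1} the rescaled word metrics of $\Gamma'$ converge to a sub-Finsler Carnot group $G$ whose Lie algebra is the graded algebra of $\mathfrak n$.

A subsequence of the corresponding rescalings of $X$, with normalized measures, converges to a $CD(0,\infty)$ space with a doubling measure. The quasi-isometry induces a bi-Lipschitz homeomorphism between this space and $G$. By Theorem \ref{main} the group $G$ is abelian, and hence so are $\mathfrak n$ and $\Gamma'$. The last assertion follows from the \v Svarc--Milnor lemma.
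\end{proof}

\subsubsection*{The article is organized as follows.}

Section 2 collects what we need about the curvature-dimension condition, Carnot groups, convex functions and needles.

Section 3 contains two entropy estimates for transports close to the needles. The first bounds the loss of entropy along an arbitrary transport. The second produces a small perturbation with a large loss.

In Section 4 we prove Theorem \ref{th:segments}.

In Section 5 we prove Theorem \ref{main} and deduce Corollaries \ref{cor:mfd} and \ref{cor:rect}.

\section{Preliminaries}

\subsection{Curvature-dimension condition}\label{subsec:cd}
A metric measure space $(X,d,\m)$ is a complete separable metric space with a Borel measure that has full support and is finite on bounded sets. We call $\m$ \emph{locally doubling} if for every bounded set $A$ there is $C$ such that $\m(B_{2r}(x))\le C\m(B_r(x))$ for $x\in A$ and $r\le1$. The Lebesgue differentiation theorem holds for such measures.

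Let $\mathcal P^2(X)$ be the space of probability measures with finite second moment, with the Wasserstein distance $W_2$. An \emph{optimal plan} from $\mu_0$ to $\mu_1$ is a probability measure $\Pi$ on constant speed geodesics $\gamma:[0,1]\to X$ under which $(\gamma_0,\gamma_1)$ is a $W_2$-optimal coupling of $\mu_0$ and $\mu_1$. We write $\mu_t$ for the law of $\gamma_t$. Every $W_2$-geodesic arises in this way. The entropy is $\Ent(\mu)=\int\rho\log\rho\,d\m$ if $\mu=\rho\m$, and $+\infty$ if $\mu$ is not absolutely continuous.

\begin{definition}[\cite{St,LV}]
The space satisfies $CD(K,\infty)$ if any $\mu_0,\mu_1\in\mathcal P^2(X)$ of finite entropy are joined by an optimal plan such that for all $t\in[0,1]$
\[
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)-\frac K2t(1-t)W_2(\mu_0,\mu_1)^2 .
\]
\end{definition}

Only one such plan is required, and we make no non-branching assumption. For the condition $CD(K,N)$ with $N<\infty$ we refer to \cite{St,Vil}. We use that it implies $CD(K,\infty)$, that the space is proper and geodesic, and that $\m$ is locally doubling. If $K=0$, the doubling constant is $2^N$ at all scales.

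If $(X,d,\m)$ satisfies $CD(K,\infty)$, then $(X,d/r,c\m)$ satisfies $CD(r^2K,\infty)$ for $r,c>0$. The condition $CD(K,\infty)$ is stable under pointed measured Gromov--Hausdorff convergence \cite{GMS}.

\begin{theorem}[Rajala, \cite{Raj}]\label{th:rajala}
Let $X$ be a proper $CD(K,\infty)$ space and let $\mu_0,\mu_1\le c\,\m$ be probability measures supported in a common set of diameter at most $R$. Then there is an optimal plan from $\mu_0$ to $\mu_1$ with $\mu_t\le C(K,R)\,c\,\m$ for all $t\in[0,1]$.
\end{theorem}

\subsection{Carnot groups}
We refer to \cite{LD2} for the following facts. Let $\mathfrak g=V_1\oplus\dots\oplus V_s$ be the Lie algebra of $G$, where $V_{j+1}=[V_1,V_j]$ and $V_{s+1}=0$. Fix a scalar product on $\mathfrak g$ for which the layers are orthogonal. We use exponential coordinates $x=(x_1,\dots,x_s)$, $x_j\in V_j$. Lebesgue measure $\vol$ is a bi-invariant Haar measure, and $\pi(x)=x_1$ is a homomorphism onto $V=V_1$. The dilations $\delta_\lambda(x)=(\lambda x_1,\dots,\lambda^sx_s)$ are automorphisms.

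For $v\in\mathfrak g$ let $X_vf(x)=\frac d{dt}\big|_{t=0}f(x\exp(tv))$. These vector fields have polynomial coefficients, and
\begin{equation}\label{eq:homog}
X_v(f\circ\delta_\lambda)=\lambda^j(X_vf)\circ\delta_\lambda\quad\text{for }v\in V_j .
\end{equation}
An absolutely continuous curve is \emph{horizontal} if $\dot\gamma_t=X_{v_\gamma(t)}(\gamma_t)$ with $v_\gamma(t)\in V$ for a.e.\ $t$. Then $v_\gamma=(\pi\circ\gamma)'$. The distance $d_{\|\cdot\|}$ is the infimum of $\int\|v_\gamma\|\,dt$ over horizontal curves with given endpoints. It is proper and geodesic, and $\delta_\lambda$ multiplies it by $\lambda$. Its Lipschitz curves are horizontal, with metric speed $\|v_\gamma\|$. The map $\pi$ is $1$-Lipschitz into $(V,\|\cdot\|)$.

\begin{theorem}[Pansu, \cite{P2}]\label{th:pansu}
Let $f:(G,d_c)\to\R$ be Lipschitz. For $\vol$-a.e.\ $x$ the map $v\in V\mapsto X_vf(x)$ is defined and linear, and $f(y)=f(x)+X_{\pi(y)-\pi(x)}f(x)+o(d_c(x,y))$ as $y\to x$.
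\end{theorem}

\subsection{Convex functions}\label{subsec:convex}
Let $H:\R^k\to\R$ be convex, $k\ge2$. The subdifferentials $\partial H(p)$ are nonempty, compact, convex and locally uniformly bounded, and $\partial H$ has closed graph. By the mean value theorem $H(p+q)-H(p)=\langle q,v\rangle$ for some $v\in\partial H(p+\tau q)$, $\tau\in[0,1]$. The distributional Laplacian $\Delta H$ is a nonnegative Radon measure. We set
\[
\Sigma=\{p:\dim\partial H(p)\ge2\},\qquad
S_r(p)=\bigcup_{|q|\le r}\partial H(p+q),\qquad \eps_r(p)=\diam S_r(p).
\]
The sets $S_r(p)$ are compact and $\eps_r$ is upper semicontinuous.

\begin{lemma}\label{lem:null}
$\Delta H(\Sigma)=0$.
\end{lemma}
\begin{proof}
The set $\Sigma$ is countably $\mathcal H^{k-2}$-rectifiable \cite{AAC}, so $\mathcal H^{k-1}(\Sigma)=0$. Since $H$ is locally Lipschitz, testing $\Delta H$ with a cut-off function gives $\Delta H(B_r(p))\le Cr^{k-1}$ for $r\le1$, locally uniformly in $p$. Hence $\Delta H$ vanishes on $\mathcal H^{k-1}$-null sets.
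\end{proof}

\begin{lemma}\label{lem:tube}
For every compact set $A\subset\R^k$
\[
\limsup_{r\to0}\frac1r\int_A\eps_r(p)\,dp\le C(k)\,\Delta H(A).
\]
\end{lemma}
\begin{proof}
Fix $p$ and $v\in\partial H(p)$, and let $h(q)=H(p+q)-H(p)-\langle q,v\rangle\ge0$. The mean value $M(\tau)$ of $h$ on the sphere $\{|q|=\tau\}$ is convex and nondecreasing, and $M(0)=0$. So for a.e.\ $\tau$ the divergence theorem gives
\[
M(\tau)\le\tau M'(\tau)=C\tau^{2-k}\Delta H(B_\tau(p)).
\]
Every subgradient of $h$ on $\overline B_r(0)$ has length at most $r^{-1}\max_{\overline B_{2r}(0)}h$. By the sub-mean value inequality on balls of radius $2r$, this maximum is at most $2^kM(4r)$. Therefore $\eps_r(p)\le Cr^{1-k}\Delta H(B_{5r}(p))$. Fubini's theorem yields $\int_A\eps_r\le Cr\,\Delta H(B_{5r}(A))$, and the claim follows.
\end{proof}

\subsection{$1D$ localisation for linear functions}
Let $0\ne b\in V$. Choose $p\in V$ of dual norm $1$ with $\langle p,b\rangle=\|b\|$. Then $u=\langle p,\pi\rangle$ is $1$-Lipschitz for $d_{\|\cdot\|}$. It grows at the maximal rate along the lines
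\[
t\mapsto\Phi^b_t(x):=x\exp(tb),
\]
so these lines are transport geodesics of $u$. They form a partition of $G$, and we call them the \emph{needles in direction $b$}. The flow $\Phi^b_t$ preserves $\vol$, that is, the disintegration of $\vol$ has constant density along the needles. In particular $t\mapsto(\Phi^b_t)_\#\mu$ is a $W_2$-geodesic of constant entropy for every $\mu\in\mathcal P^2(G)$.

To compare a horizontal curve $\gamma$ with the needles, we slide it back and put $y_t=\Phi^b_{-t}(\gamma_t)$. The left logarithmic derivative of $y_t$ is $\Ad_{\exp(tb)}v_\gamma(t)-b$, and $\Ad_{\exp(tb)}b=b$. Hence for smooth $f$ and a.e.\ $t$
\begin{equation}\label{eq:slide}
\frac d{dt}f(y_t)=X_{A^b_t(v_\gamma(t)-b)}f(y_t),\qquad\text{where }A^b_t:=\Ad_{\exp(tb)} .
\end{equation}
For $w\in V$ we have
\begin{equation}\label{eq:ad}
A^b_tw\in w+t[b,w]+(V_3\oplus\dots\oplus V_s).
\end{equation}

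\section{Applying $1D$ localisation}\label{sec:apply}

In this section $G$ is not abelian and entropy is taken with respect to $\vol$. The constants $C$ and $C_0$ depend only on $G$ and the scalar product. Define
\[
F(x)=\big(1+|x_1|^4+|x_2|^2\big)^{1/4},\qquad
F_0(x)=\Big(1+\sum_{j=1}^s|x_j|^{\ell/j}\Big)^{1/\ell},\quad \ell=2\cdot s!\,.
\]
For $v\in V_1$ and $z\in V_2$ one computes
\[
X_vF=\frac{4|x_1|^2\langle x_1,v\rangle+\langle x_2,[x_1,v]\rangle}{4F^3},\qquad
X_zF=\frac{\langle x_2,z\rangle}{2F^3}.
\]
Both are bounded functions, and the fields of the higher layers annihilate $F$. The polynomial $P=F_0^\ell-1$ is homogeneous of degree $\ell$ under dilations. For $v\in V_j$ the polynomial $X_vP$ is homogeneous of degree $\ell-j$, so $|X_vP|\le C|v|F_0^{\ell-j}$. Hence $|X_vF_0|\le C|v|$ for all $v\in\mathfrak g$.

For $\lambda\ge1$ we consider the probability measure
\[
\mu^\lambda=e^{\psi_\lambda}\vol,\qquad \psi_\lambda=-F\circ\delta_\lambda-F_0+c_\lambda,
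\]
where $c_\lambda$ is the normalizing constant. Since $F_0$ is comparable to $1+d_c(0,\cdot)$, the function $\psi_\lambda$ has linear growth, and $\mu^\lambda$ has finite second moment and finite entropy. By \eqref{eq:homog} and \eqref{eq:ad}, for $b,w\in V$ with $|b|\le1$ and $t\in[0,1]$,
\begin{equation}\label{eq:key}
\Big|X_{A^b_tw}\psi_\lambda+t\lambda^2\,(X_{[b,w]}F)\circ\delta_\lambda\Big|\le C\lambda|w|\quad\text{on }G.
\end{equation}

\subsection{First application}
A transport can only lose entropy by leaving the needles, and at small times it loses little.

\begin{proposition}\label{prop:first}
Let $\Pi$ be an optimal plan for $d_{\|\cdot\|}$ from $\mu_0=\mu^\lambda$ to some $\mu_1\in\mathcal P^2(G)$. Let $b\in V$ with $0<|b|\le1$ and put $D(\tau)=\int|v_\gamma(\tau)-b|\,d\Pi(\gamma)$. Then for all $t\in[0,1]$
\[
\Ent(\mu_0)-\Ent(\mu_t)\le C_0\int_0^t(\lambda+\tau\lambda^2)\,D(\tau)\,d\tau .
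\]
\end{proposition}
\begin{proof}
Since $\Phi^b_t$ preserves $\vol$, the function $\exp(\psi_\lambda\circ\Phi^b_{-t})$ is a probability density. The relative entropy of $\mu_t$ with respect to it is nonnegative, which means $\Ent(\mu_t)\ge\int\psi_\lambda\circ\Phi^b_{-t}\,d\mu_t$. For $t=0$ equality holds. Together with \eqref{eq:slide} this gives
\begin{align*}
\Ent(\mu_t)-\Ent(\mu_0)&\ge\int\big[\psi_\lambda(\Phi^b_{-t}(\gamma_t))-\psi_\lambda(\gamma_0)\big]\,d\Pi(\gamma)\\
&=\int\!\!\int_0^tX_{A^b_\tau(v_\gamma(\tau)-b)}\psi_\lambda\big(\Phi^b_{-\tau}(\gamma_\tau)\big)\,d\tau\,d\Pi(\gamma).
\end{align*}
By \eqref{eq:key} the last integrand is at most $C_0(\lambda+\tau\lambda^2)|v_\gamma(\tau)-b|$ in absolute value.
\end{proof}

\subsection{Second application}
Next we use the term of order $\lambda^2$ in \eqref{eq:key} to lower the entropy at time $1$.

\begin{proposition}\label{prop:second}
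Let $b_i,w_i\in V$ with $|b_i|\le1$, $b_i\to b$, $0\ne w_i\to0$ and $w_i/|w_i|\to\bar w$. Assume $z:=[b,\bar w]\ne0$. Then there are $a>0$ and $\lambda_0$ with the following property. For every $\lambda\ge\lambda_0$ there is $\theta\in C_c^\infty(G,[0,1])$ such that the maps
\[
T_i(x)=x\exp\big(b_i+\theta(x)w_i\big)
\]
are diffeomorphisms for large $i$ and
\[
\lim_{i\to\infty}\frac{\Ent((T_i)_\#\mu^\lambda)-\Ent(\mu^\lambda)}{|w_i|}\le-3a\lambda^2 .
\]
\end{proposition}
\begin{proof}
Fix $\lambda$ and $\theta$ for the moment, and let $\tilde T_i=\Phi^{b_i}_{-1}\circ T_i$. The measures $(T_i)_\#\mu^\lambda$ and $(\tilde T_i)_\#\mu^\lambda$ have the same entropy. The expression $x\exp(b'+\theta(x)w)\exp(-b')$ is smooth in $(x,b',w)$, and it equals $x$ if $w=0$ or $x\notin\supp\theta$. By the formula for the differential of $\exp$ we therefore have, in exponential coordinates,
\[
\tilde T_i=\mathrm{id}+Y_i+O(|w_i|^2)\ \text{ in }C^1,\qquad Y_i=\theta\int_0^1X_{A^{b_i}_tw_i}\,dt .
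\]
The error term is supported in $\supp\theta$ and its constant is independent of $i$. So $\tilde T_i$ is a diffeomorphism for large $i$, and $\log\det D\tilde T_i=\dv Y_i+O(|w_i|^2)$. Changing variables and integrating by parts we obtain
\[
\Ent((T_i)_\#\mu^\lambda)-\Ent(\mu^\lambda)=-\int\log\det D\tilde T_i\,d\mu^\lambda=\int Y_i\psi_\lambda\,d\mu^\lambda+O(|w_i|^2).
\]
Hence the limit in the statement exists. By \eqref{eq:key} it equals
\begin{equation}\label{eq:limit}
\int\theta\int_0^1X_{A^b_t\bar w}\psi_\lambda\,dt\,d\mu^\lambda\le-\frac{\lambda^2}2\int\theta\,(X_zF)\circ\delta_\lambda\,d\mu^\lambda+C\lambda .
\end{equation}

It remains to choose $\theta$. Let $g(x_1,x_2)$ be the integral of $e^{-F_0}$ over the variables $x_3,\dots,x_s$, with $g=e^{-F_0}$ if $s=2$. This function is positive, bounded and continuous. We regard $F$ and $X_zF$ as functions of $y\in V_1\oplus V_2$. By dominated convergence, as $\lambda\to\infty$,
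\[
\int(X_zF)_+\circ\delta_\lambda\,d\mu^\lambda
=\frac{\int(X_zF)_+\,e^{-F}g(y_1/\lambda,y_2/\lambda^2)\,dy}{\int e^{-F}g(y_1/\lambda,y_2/\lambda^2)\,dy}
\longrightarrow\frac{\int(X_zF)_+\,e^{-F}dy}{\int e^{-F}dy}=:\alpha .
\]
Here $\alpha>0$ because $z\neq0$. For each large $\lambda$ we approximate the indicator function of $\{\langle x_2,z\rangle>0\}$ in $L^1(\mu^\lambda)$ and find $\theta$ with $\int\theta\,(X_zF)\circ\delta_\lambda\,d\mu^\lambda\ge\alpha/2$. Then the right hand side of \eqref{eq:limit} is at most $-\alpha\lambda^2/4+C\lambda$, and the claim follows with $a=\alpha/24$.
\end{proof}

\section{Stable segments in normed spaces}\label{sec:segments}

We identify $V$ with $\R^k$ by the scalar product and write $\omega(v,v')=\langle Jv,v'\rangle$ with $J\ne0$ skew-symmetric. In particular $k\ge2$. Let $L(v)=\frac12\|v\|^2$ and let $H(p)=\frac12\|p\|_*^2$ be its Legendre transform. We use the notation of Subsection \ref{subsec:convex} for this $H$. The convex function
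\[
L_p(v)=L(v)+H(p)-\langle p,v\rangle
\]
is nonnegative and vanishes exactly on $\partial H(p)$.

\begin{lemma}\label{lem:criteria}
\begin{enumerate}[(i)]
\item If $\partial H(p)$ is a segment $[b,b+w]$, $w\neq0$, then $[b,b+\tau w]$ is $1$-stable for every $\tau\in(0,1]$.
\item If $b,b+w\in S_r(p)$, $w\ne0$, then $[b,b+w]$ is $\Lambda$-stable with $\Lambda=2\eps_r(p)/|w|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi,\xi'$ be as in Definition \ref{def:stable} for the segment in question. Since $L_p-L$ is affine, we have $\E L_p(\xi)\le\E L_p(\xi')$.

(i) Here $L_p(\xi')=0$, so $\xi\in[b,b+w]$ almost surely. As $b$ is an endpoint of this segment, $\E|\xi-b|=|\E\xi-b|=|\E\xi'-b|\le\tau|w|$.

(ii) Write $\eps=\eps_r(p)$. By the mean value theorem
\begin{equation}\label{eq:mvt}
|H(p+q)-H(p)-\langle q,v\rangle|\le r\eps\quad\text{for }|q|\le r,\ v\in S_r(p).
\end{equation}
If $v\in\partial H(p+q)$ with $|q|\le r$, then $L(v)=\langle p+q,v\rangle-H(p+q)$, and \eqref{eq:mvt} gives $L_p(v)\le r\eps$. By convexity $L_p\le r\eps$ on $[b,b+w]$. Hence $\E L_p(\xi)\le r\eps$.

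For arbitrary $v\in V$ and $|q|\le r$ we have $L(v)\ge\langle p+q,v\rangle-H(p+q)$. Applying \eqref{eq:mvt} to $b$ we get $L_p(v)\ge\langle q,v-b\rangle-r\eps$. The supremum over $q$ gives $r|v-b|\le L_p(v)+r\eps$. Thus $\E|\xi-b|\le2\eps$.
\end{proof}

Consider the upper semicontinuous functions and the compact set
\[
\Omega_r(p)=\max\{|\omega(v,v')|:v,v'\in S_r(p)\},\qquad A=\{H\le2\}.
\]
The next lemma is the counterpart of Lemma \ref{lem:tube}. It expresses that the Hamiltonian trajectories of $H$ stay in compact level sets and therefore have to bend. The proof is the classical virial identity.

\begin{lemma}\label{lem:virial}
$\displaystyle\liminf_{r\to0}\frac1r\int_A\Omega_r(p)\,dp>0$.
\end{lemma}
\begin{proof}
Let $\zeta_r$ be a standard even mollifier supported in $\overline B_r(0)$, and put $H_r=H*\zeta_r\ge H$ and $Z=J\nabla H_r$. Since $J$ is skew-symmetric,
\[
\dv Z=0,\qquad\langle Z,\nabla H_r\rangle=0 .
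\]
Moreover $DZ\cdot Z=J\,(D^2H_r\cdot Z)$, and the $l$-th component of $D^2H_r\cdot Z$ at $p$ is
\[
\omega(\nabla H_r,\partial_l\nabla H_r)(p)=\iint\omega\big(\nabla H(q),\nabla H(q')\big)\,\zeta_r(p-q)\,\partial_l\zeta_r(p-q')\,dq\,dq' .
\]
Therefore $|DZ\cdot Z|\le C\Omega_r/r$ with $C$ independent of $r$.

Let $\chi:\R\to[0,1]$ be smooth with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The vector field $\chi(H_r)\langle p,Z\rangle Z$ is supported in $A$ and has divergence $\chi(H_r)\big(|Z|^2+\langle p,DZ\cdot Z\rangle\big)$. The integral of this divergence vanishes, so
\[
\int\chi(H_r)\,|J\nabla H_r|^2\,dp\le\frac Cr\int_A\Omega_r\,dp .
\]
As $r\to0$ the left hand side converges to $\int\chi(H)|J\nabla H|^2dp$. If this were zero, then $\langle\nabla H,Jq\rangle=0$ a.e.\ near the origin for every $q$. For $Jq\ne0$ and small $\tau\neq0$ we would get $H(\tau Jq)=H(0)=0$, which is impossible.
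\end{proof}

\begin{proof}[Proof of Theorem \ref{th:segments}]
Assume that there is no such sequence of segments. Since $\omega(v,v')=\omega(v,v'-v)$, there is $C_1$ such that
\begin{equation}\label{eq:trivial}
|\omega(v,v')|\le C_1|v'-v|\quad\text{for }p\in A,\ r\le1,\ v,v'\in S_r(p).
\end{equation}

If $\partial H(p)$ is a segment $[b,b+w]$, then $\omega(b,w)=0$. Otherwise the segments $[b,b+w/i]$ would satisfy \eqref{eq:seq}, and they are $1$-stable by Lemma \ref{lem:criteria}(i). Hence
\begin{equation}\label{eq:edges}
\omega=0\ \text{ on }\partial H(p)\times\partial H(p)\quad\text{for all }p\notin\Sigma .
\end{equation}

Fix $c>0$. We claim that there is $\bar\eps>0$ such that for $p\in A$ and $0<r\le1$
\begin{equation}\label{eq:small}
\eps_r(p)\le\bar\eps\quad\Longrightarrow\quad\Omega_r(p)\le c\,\eps_r(p).
\end{equation}
If not, there are $p_i\in A$, $r_i\le1$ and $b_i,b_i+w_i\in S_{r_i}(p_i)$ with $\eps_{r_i}(p_i)\to0$ and
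\[
c|w_i|\le c\,\eps_{r_i}(p_i)<|\omega(b_i,w_i)|\le C_1|w_i| .
\]
In particular $0\ne w_i\to0$. By Lemma \ref{lem:criteria}(ii) the segments $[b_i,b_i+w_i]$ are $2C_1/c$-stable. The $b_i$ are bounded, so a subsequence satisfies \eqref{eq:seq}. This proves the claim.

Let $A'$ be the set of $p\in A$ such that $|\omega(v,v')|\ge c\bar\eps$ for some $v,v'\in\partial H(p)$. It is compact, and $A'\subset\Sigma$ by \eqref{eq:edges}. Let $\tau>0$. Since $\partial H$ has closed graph, $\Omega_r<c\bar\eps$ on the compact set $A\setminus B_\tau(A')$ for all small $r$. Then $\Omega_r\le c\,\eps_r$ on this set: this is clear where $\eps_r>\bar\eps$, and it is \eqref{eq:small} elsewhere. On the rest of $A$ we have $\Omega_r\le C_1\eps_r$ by \eqref{eq:trivial}. So Lemma \ref{lem:tube} gives
\[
\limsup_{r\to0}\frac1r\int_A\Omega_r\,dp\le C(k)\Big(c\,\Delta H(A)+C_1\,\Delta H\big(\overline{B_\tau(A')}\big)\Big).
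\]
As $\tau\to0$ the last term tends to $C_1\Delta H(A')$, which is zero by Lemma \ref{lem:null}. Since $c$ was arbitrary, the left hand side vanishes. This contradicts Lemma \ref{lem:virial}.
\end{proof}

\section{Proof of Theorem \ref{main}}

In Steps 1 and 2 we treat sub-Finsler distances with the Haar measure, which already proves Conjecture \ref{conj}. Steps 3 to 5 reduce the general case to this one by two blow-ups. These follow familiar lines. For the invariance of tangent measures along families of curves compare \cite{AM,CKS}, and for metric differentiation compare \cite{Kir,Pau}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $G$ is not abelian.

\smallskip
{\bf 1.} Assume first that $d=d_{\|\cdot\|}$ and $\m=\vol$. Dilations multiply $d$ and $\vol$ by constants. Hence the space satisfies $CD(-\kappa,\infty)$ for every $\kappa>0$.

Choose $0\ne z_0\in V_2$. The form $\omega(v,v')=\langle z_0,[v,v']\rangle$ on $V$ is not zero. Theorem \ref{th:segments} gives $\Lambda$-stable segments $[b_i,b_i+w_i]$ satisfying \eqref{eq:seq}, and in particular $[b,\bar w]\ne0$. Stability is invariant under multiplication by positive scalars, so we may assume $0<|b_i|\le1$.

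Let $a$ and $\lambda_0$ be as in Proposition \ref{prop:second}. Fix $\lambda\ge\max\{\lambda_0,1\}$ and take the corresponding $\theta$ and $T_i$. Put $\mu_0=\mu^\lambda$ and $\mu_1=(T_i)_\#\mu_0\in\mathcal P^2(G)$, where $i$ is so large that
\[
\Ent(\mu_1)-\Ent(\mu_0)\le-2a\lambda^2|w_i| .
\]
Choose $\kappa>0$ with $\frac\kappa2W_2(\mu_0,\mu_1)^2\le a\lambda^2|w_i|$. By $CD(-\kappa,\infty)$ there is an optimal plan $\Pi$ from $\mu_0$ to $\mu_1$ with
\begin{equation}\label{eq:drop}
\Ent(\mu_0)-\Ent(\mu_t)\ge a\lambda^2|w_i|\,t\quad\text{for all }t\in[0,1].
\end{equation}

{\bf 2.} Let $\xi=v_\gamma(t)$, where $(\gamma,t)$ has law $\Pi\otimes dt$. Let $\xi'=b_i+\theta(x)w_i$, where $x$ has law $\mu_0$. Then $\xi'\in[b_i,b_i+w_i]$ and
\[
\E\xi=\int\pi\,d\mu_1-\int\pi\,d\mu_0=\E\xi' .
\]
By optimality of $\Pi$ we also have
\[
\E\|\xi\|^2=W_2(\mu_0,\mu_1)^2\le\int d(x,T_i(x))^2\,d\mu_0(x)\le\E\|\xi'\|^2 .
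\]
Put $D(\tau)=\int|v_\gamma(\tau)-b_i|\,d\Pi(\gamma)$. Stability of the segment yields
\begin{equation}\label{eq:close}
\int_0^1D(\tau)\,d\tau=\E|\xi-b_i|\le\Lambda|w_i| .
\end{equation}
On the other hand, \eqref{eq:drop} and Proposition \ref{prop:first} give
\[
a|w_i|\,t\le C_0\int_0^t(\lambda^{-1}+\tau)\,D(\tau)\,d\tau\quad\text{for all }t\in[0,1].
\]
We divide by $t^2$ and integrate over $t\in[\lambda^{-1},1]$. By Fubini's theorem and \eqref{eq:close},
\[
a|w_i|\log\lambda\le C_0\int_0^1\frac{\lambda^{-1}+\tau}{\max\{\lambda^{-1},\tau\}}\,D(\tau)\,d\tau\le2C_0\Lambda|w_i| .
\]
The constants $a$, $C_0$ and $\Lambda$ do not depend on $\lambda$. For large $\lambda$ this is a contradiction.

\smallskip
{\bf 3.} We turn to the general case and choose $\beta\ge1$ with $\beta^{-1}d_c\le d\le\beta d_c$. From now on balls in $G$ are taken with respect to $d_c$. For $x\in G$ and $0<r\le1$ put
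\[
\iota_r(y)=x\,\delta_r(y),\qquad d_r(y,y')=\frac{d(\iota_r(y),\iota_r(y'))}r,\qquad \m_r=\frac{(\iota_r^{-1})_\#\m}{\m(B_r(x))}.
\]
Then $\beta^{-1}d_c\le d_r\le\beta d_c$, and $(G,d_r,\m_r)$ satisfies $CD(-|K|,\infty)$. By the Arzel\`a--Ascoli theorem and local doubling there is a sequence $r\to0$ along which $d_r\to d_\infty$ locally uniformly and $\m_r\to\m_\infty$ in duality with $C_c(G)$. The measure $\m_\infty$ is doubling and has full support. By stability of the curvature bound, $(G,d_\infty,\m_\infty)$ again satisfies the assumptions of the theorem. We call it a blow-up at $x$.

\smallskip
{\bf 4.} We show that $\m_\infty$ is a Haar measure if $x$ is suitably chosen.

Consider the countable family of balls with rational radius and center in a fixed countable dense set. For each pair $B,B'$ in this family fix a plan $\Pi$ as in Theorem \ref{th:rajala} from $\mu_0=\m|_B/\m(B)$ to $\mu_1=\m|_{B'}/\m(B')$. Its geodesics are horizontal with uniformly bounded $v_\gamma$. So there is a bounded Borel map $\eta_\Pi:G\to V$ such that
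\[
\int f\,\eta_\Pi\,d\m=\int\!\!\int_0^1f(\gamma_t)\,v_\gamma(t)\,dt\,d\Pi(\gamma)
\]
for all bounded Borel functions $f$. For $f\in C_c^\infty(G)$ it follows that
\begin{equation}\label{eq:div}
\Big|\int X_{\eta_\Pi(y)}f(y)\,d\m(y)\Big|=\Big|\int f\,d\mu_1-\int f\,d\mu_0\Big|\le C_\Pi\int|f|\,d\m .
\end{equation}

We claim that for $\m$-a.e.\ $y$ the countably many vectors $\eta_\Pi(y)$ span $V$. The set where they do not is covered by the sets
\[
E_q=\Big\{y:\ |\langle q,\eta_\Pi(y)\rangle|\le\frac{|\eta_\Pi(y)|}{8\beta^2}\text{ for all }\Pi\Big\},
\]
where $q$ runs through a countable dense set of unit vectors. Suppose $\m(E_q)>0$ and let $y$ be a density point of $E_q$. For small rational $r$ take balls $B,B'$ of the family, of radius $r/10$, with centers within $r/10$ of $y$ and of $y\exp(rq)$ respectively. For the corresponding plan
\[
\int\langle q,\eta_\Pi\rangle\,d\m=\int\langle q,\pi\rangle\,d\mu_1-\int\langle q,\pi\rangle\,d\mu_0\ge\frac r2 .
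\]
Its geodesics satisfy $|v_\gamma|\le2\beta^2r$ and stay in $\hat B=B_{3\beta^2r}(y)$. Hence $\int|\eta_\Pi|\,d\m\le2\beta^2r$. By Theorem \ref{th:rajala} and local doubling, $|\eta_\Pi|\le Cr\,1_{\hat B}/\m(\hat B)$ a.e., with $C$ independent of $r$. We split the integral into its parts over $E_q$ and over the complement, and get
\[
\frac r2\le\frac r4+Cr\,\frac{\m(\hat B\setminus E_q)}{\m(\hat B)} .
\]
This is false for small $r$, and the claim follows.

Now let $x$ be a Lebesgue point of all $\eta_\Pi$ at which they span $V$. For $f\in C_c^\infty(G)$ we apply \eqref{eq:div} to $f\circ\iota_r^{-1}$ and obtain
\[
\Big|\int X_{\eta_\Pi(\iota_r(y))}f(y)\,d\m_r(y)\Big|\le C_\Pi\,r\int|f|\,d\m_r .
\]
In the limit $\int X_vf\,d\m_\infty=0$ for $v=\eta_\Pi(x)$, and by linearity for all $v\in V$. So $\m_\infty$ is invariant under right translations by $\exp(V)$. Since $\exp(V)$ generates $G$, the measure $\m_\infty$ is a multiple of $\vol$. Replacing the space by this blow-up, we may assume $\m=\vol$.

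\smallskip
{\bf 5.} Finally we show that $d_\infty$ is a sub-Finsler distance if $x$ is suitably chosen.

Let $f_j=d(y_j,\cdot)$ for a dense sequence $(y_j)$. Let $G'$ be a Borel set of full measure on which the conclusion of Theorem \ref{th:pansu} holds for all $f_j$. For $y\in G'$ define a seminorm on $V$ by
\[
\|v\|_y=\sup_j|X_vf_j(y)|\le\beta|v| .
\]
The metric speed of a Lipschitz curve $\gamma$ in $(G,d)$ equals $\sup_j|(f_j\circ\gamma)'|$ almost everywhere. Hence it equals $\|v_\gamma(t)\|_{\gamma_t}$ for a.e.\ $t$ with $\gamma_t\in G'$. Likewise, the metric speed in $(G,d_r)$ is $\|v_\gamma(t)\|_{\iota_r(\gamma_t)}$ for a.e.\ $t$ with $\iota_r(\gamma_t)\in G'$.

Let $x\in G'$ be a Lebesgue point of $y\mapsto\|v\|_y$ for a countable dense set of $v$, and put $\|\cdot\|=\|\cdot\|_x$. The seminorms are equi-Lipschitz in $v$, so
\begin{equation}\label{eq:L1}
\sup_{|v|=1}\big|\,\|v\|_{\iota_r(\cdot)}-\|v\|\,\big|\longrightarrow0\quad\text{in }L^1_{loc}(\vol).
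\end{equation}
For every ball $B$ and every $v\in V$, Fubini's theorem, right invariance of $\vol$ and \eqref{eq:L1} give
\[
\int_Bd_r(y,y\exp v)\,dy\le\int_0^1\!\!\int_B\|v\|_{\iota_r(y\exp(tv))}\,dy\,dt\longrightarrow\vol(B)\,\|v\| .
\]
Thus $d_\infty(y,y\exp v)\le\|v\|$ for all $y$ and $v$. In particular $\|v\|\ge\beta^{-1}|v|$, so $\|\cdot\|$ is a norm. Approximating the velocity $v_\gamma$ of a horizontal curve in $L^1$ by step functions, we conclude $d_\infty\le d_{\|\cdot\|}$.

For the opposite inequality fix two balls $B,B'$. Let $\Pi_r$ be a plan as in Theorem \ref{th:rajala} for $(G,d_r,\vol)$ between the uniform distributions on $B$ and $B'$. Uniformly in $r$, its geodesics stay in a compact set and have bounded $v_\gamma$, and the laws of $\gamma_t$ have bounded densities. Therefore \eqref{eq:L1} implies
\begin{align*}
\sup_{B\times B'}d_r&\ge\int\!\!\int_0^1\|v_\gamma(t)\|_{\iota_r(\gamma_t)}\,dt\,d\Pi_r\\
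&=\int\!\!\int_0^1\|v_\gamma(t)\|\,dt\,d\Pi_r+o(1)\ \ge\ \inf_{B\times B'}d_{\|\cdot\|}+o(1).
\end{align*}
We let $r\to0$ and then shrink the balls to points. This gives $d_\infty\ge d_{\|\cdot\|}$.

So $(G,d_{\|\cdot\|},\vol)$ satisfies $CD(-|K|,\infty)$, which was excluded in Steps 1 and 2.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:mfd} and \ref{cor:rect}]
By Subsection \ref{subsec:cd}, every tangent cone of a $CD(K,N)$ space $X$ carries a doubling measure for which it satisfies $CD(-|K|,\infty)$. By Theorem \ref{main}, no tangent cone of $X$ is bi-Lipschitz homeomorphic to a non-abelian Carnot group.

The regular points of a sub-Riemannian manifold $M$, that is the points where the growth vector is locally constant, are dense. At a regular point the tangent cone is a Carnot group of dimension $\dim M$ whose first layer has the dimension of the distribution \cite{Bel}. For a regular point in $O$ this group is not abelian. A bi-Lipschitz homeomorphism from $O$ onto an open subset of $X$ would induce one from this group onto a tangent cone of $X$. Since sub-Finsler distances are locally bi-Lipschitz equivalent to the sub-Riemannian one, Corollary \ref{cor:mfd} follows.

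By Le Donne's theorem \cite{LD}, if a geodesic space with a locally doubling measure has unique tangent cones almost everywhere, then almost all of them are sub-Finsler Carnot groups. This gives Corollary \ref{cor:rect}(i). Part (ii) is proved in \cite[Section 3]{MMR}, using Bate's rectifiability criterion \cite{Ba}, under the assumption that Conjecture \ref{conj} holds. So it follows from Corollary \ref{maincor}.
\end{proof}

\begin{example}
We illustrate why the direction of the needles has to be selected.

If $\|\cdot\|=|\cdot|$, the assumptions in Definition \ref{def:stable} give $\E|\xi-b|^2\le\E|\xi'-b|^2\le|w|^2$. So every segment is $1$-stable, and Section \ref{sec:segments} is not needed.

Now let $\|\cdot\|$ be the maximum norm on $\R^k$, and let $b=(1,0,\dots,0)$ and $v=(0,1,0,\dots,0)$. Take $\xi'=b$, and $\xi=b\pm v$ with probability $\frac12$ each. This shows that a segment $[b,b+w]$ can only be $\Lambda$-stable if $\Lambda\ge1/|w|$. So the cost and the mean velocity of a transport do not keep it close to the needles in direction $b$.

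On the other hand, by Lemma \ref{lem:criteria}(i) a segment is $1$-stable if it starts at a vertex of the unit cube and runs along an edge. The vertices span $\R^k$, and so do the edge directions at each vertex. Hence for every $\omega\ne0$ some vertex $b$ and some edge direction $\bar w$ at $b$ satisfy $\omega(b,\bar w)\ne0$.
\end{example}

\end{document}
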